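\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title{Oriented cobordism classes of closed hyperbolic manifolds}
\author{Claude}
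\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which oriented cobordism classes contain a closed real hyperbolic manifold. In each dimension $n\geq 2$ they are exactly the classes of finite order. In particular there is a closed orientable hyperbolic $5$-manifold which does not bound, contrary to a conjecture of Lafont and Roy. The proof rests on a formula for the sum of the cobordism classes of certain twists of a single arithmetic manifold. Twists indexed by flat orbifolds, and not only by flat manifolds, are used to reach every class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented manifold of dimension $n\geq 2$ carrying a metric of constant curvature $-1$, and let $\Omega_n$ be the oriented cobordism group. The bundle $TM\oplus\R$ is flat, so the Pontryagin numbers of $M$ vanish. By theorems of Thom \cite{Thom} and Wall \cite{Wall}, the class of $M$ in $\Omega_n$ therefore has order at most $2$, and is determined by the Stiefel--Whitney numbers of $M$. Lafont and Roy \cite{LR} conjectured that this class is always zero.

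One difficulty in testing the conjecture is that Stiefel--Whitney numbers are destroyed by every covering of even degree. Constructions which pass to an unspecified finite cover thus give no control over them.

\subsection{Known results}
Hamrick and Royster \cite{HR} proved that every closed flat manifold bounds. Sullivan \cite{Sul}, building on joint work with Deligne, proved that every closed hyperbolic manifold has a stably parallelisable finite cover. If the curvature is allowed to vary then the picture changes completely: Ontaneda \cite{Ont}, refining the strict hyperbolisation of Charney and Davis \cite{CD}, showed that every cobordism class contains a manifold with curvature arbitrarily close to $-1$.

In constant curvature $-1$, Martelli, Riolo and Slavich \cite{MRS} found closed orientable examples with $w_2\neq 0$. The work closest to ours is that of Chen \cite{Chen}, who constructed closed hyperbolic manifolds which do not bound in each dimension $n\geq 4$ with $n\not\equiv 3\pmod 4$. That result concerns unoriented cobordism. We know of no earlier orientable example in any dimension.

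\subsection{Main result}
We show that the Pontryagin numbers give the only restriction.

\begin{theorem}\label{main}
Let $n\geq 2$. A class in $\Omega_n$ contains a closed connected hyperbolic manifold if and only if it has finite order.
\end{theorem}

\begin{remark}
The manifolds we produce are arithmetic. For fixed $n$ they all cover one orbifold, defined by a unimodular quadratic form over the ring of integers of $\mathbb{Q}(\sqrt5)$.
\end{remark}

\begin{cor}\label{dimensions}
There is a closed connected orientable hyperbolic $n$-manifold which does not bound if and only if $n\in\{5,9,10,11\}$ or $n\geq 13$.
\end{cor}

\begin{cor}\label{twice a square}
For every $k\geq 1$ there is a closed connected orientable hyperbolic manifold $M$ of dimension $4k+1$ such that the order of the torsion subgroup of $H_{2k}(M,\Z)$ is twice a square.
\end{cor}

\begin{remark}
For these manifolds the linking pairing is antisymmetric but not alternating. They are topological counterparts of the odd Jacobians of Poonen and Stoll \cite{PS}.
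\end{remark}

\subsection{Reduction to a question about projective bundles}
Write $n=m+j$ with $m$ odd. Using level structures at two primes, we construct a closed oriented hyperbolic $n$-manifold $N$ with a large symmetry group, containing $j$ mutually orthogonal hypersurfaces. Their intersection $D$ is equivariantly cobordant to $\RP^m$.

Now suppose given a suitable orientable flat $D$-bundle $M$ over a flat $j$-orbifold. For each subset $S$ of the hypersurfaces, we use the monodromy of $M$ to twist $N$ along the members of $S$. This gives an orientable hyperbolic manifold $M_S$. We do not compute the individual classes $[M_S]$. However, everything which is not supported on $D$ cancels from their sum, and Theorem \ref{twisting formula} gives
\begin{equation}\label{intro formula}
\sum_{S\subseteq\{1,\dots,j\}}[M_S]=[M]
\end{equation}
in unoriented cobordism. What remains is a question with no hyperbolic geometry in it: one must show that projective bundles over flat orbifolds account for all the torsion in $\Omega_n$.

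\subsection{Comparison with earlier work}
When the base is a circle, \eqref{intro formula} says that cutting along a hypersurface and regluing by an isometry changes the cobordism class by a mapping torus. This operation, combined with the embedding theorem of Kolpakov, Reid and Slavich \cite{KRS}, underlies Chen's construction. The use of congruence conditions at two primes to distinguish totally geodesic hypersurfaces goes back to Millson \cite{Mil}. Arithmetic manifolds with a symmetric system of orthogonal hypersurfaces, and the resulting maps to a torus, are central to \cite{CD}.

To these ideas we add an exact count of fixed points, which identifies the class of $D$ in every odd dimension, and the use of orbifold bases. The latter matters because our argument with flat manifolds leaves over one class, that of an $\RP^{n-2}$-bundle over $\RP^2$. For $n=5$ this class generates $\Omega_5\cong\Z/2\Z$. We reach it by giving $\RP^2$ a flat metric with two cone points, and letting the local groups act freely on the fibre.

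\subsection{Overview of the paper}
Section \ref{sec:arith} constructs $N$ and $D$, and Section \ref{sec:twist} proves \eqref{intro formula}. In Section \ref{sec:flat} we apply this formula, first to flat manifolds and then to the orbifold just mentioned. Section \ref{sec:proj} deduces that every class of finite order is a sum of hyperbolic classes. Section \ref{sec:conn} makes the representatives connected, and Section \ref{sec:end} completes the proofs.

\subsection*{Notation and conventions}
Manifolds are smooth and need not be connected. We write $\NN_*$ for the unoriented cobordism ring, $\NN_*(B)$ for the unoriented bordism of a space $B$, and $[X]$ for the class of a closed manifold $X$ in $\NN_*$. We write $T_n$ for the torsion subgroup of $\Omega_n$. By \cite{Wall} it injects into $\NN_n$, and we identify it with its image.

Vector bundles are real. A bundle is \emph{split} if it is a sum of line bundles. The projective bundle of $V\to X$ is $\PP(V)$, and $\lambda$ is its tautological line bundle. The tangent bundle along the fibres is stably $\lambda\otimes V$. Hence, if $V$ has even rank, $\PP(V)$ is orientable if and only if $w_1(V)=w_1(X)$.

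\section{An arithmetic model for projective space}\label{sec:arith}

In this section we fix $n=m+j$, with $m\geq 1$ odd and $j\geq 1$, and construct the manifolds $N$ and $D$.

\subsection{The lattice}
Let $\phi=(1+\sqrt5)/2$ and $\OO=\Z[\phi]$. This ring is a principal ideal domain, $2$ and $3$ are prime in it, and its totally positive units are squares. Let $L=\OO^{n+1}$, with the unimodular form
\[\langle x,y\rangle=-\phi x_0y_0+x_1y_1+\dots+x_ny_n.\]
The form has signature $(n,1)$, and its Galois conjugate is positive definite. Let $\HH^n\subseteq\R^{n+1}$ be defined by $\langle x,x\rangle=-1$ and $x_0>0$. Let $\Gamma$ be the group of isometries of $L$ preserving $\HH^n$. It is a cocompact arithmetic lattice in the isometry group of $\HH^n$.

We call $v\in L$ a \emph{unit vector} if $\langle v,v\rangle=1$, and we then call the hyperplane $v^\perp\cap\HH^n$ a \emph{mirror}. The reflection in a mirror lies in $\Gamma$, so the mirrors form a locally finite family.

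\begin{notation}
Let $\q$ be the prime $(11,\phi-8)$ of $\OO$. We will use two facts.
\begin{itemize}
\item In $\OO/\q=\F_{11}$ we have $-\phi=5^2$, and $2$ is not a square.
\item In $\OO/3=\F_9$ the element $2$ is a square, and $-\phi$ is not, since it has norm $-1$.
\end{itemize}
\end{notation}

\begin{lemma}\label{lattice facts}
The following hold.
\begin{itemize}
\item[(i)] An element of $\Gamma$ of finite order which is trivial modulo $\q$ is trivial.
\item[(ii)] The $(-1)$-eigenlattice $L^-$ of an involution in $\Gamma$ has determinant in $2^k\OO^{\times2}$ for some $k\geq0$. If $L^-$ has rank $1$ then $k\leq 1$.
\item[(iii)] If the mirrors of unit vectors $v$ and $v'$ meet, then $v'=\pm v$ or $\langle v,v'\rangle=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Minkowski's lemma for $\mathrm{GL}_{n+1}(\Z_{11})$.

For (ii), the involution fixes a point of $\HH^n$, and $L^-$ is orthogonal to this point. So $L^-$ is positive definite at both real places. After inverting $2$ it is an orthogonal summand of $L$. Its determinant is therefore a totally positive unit of $\OO[1/2]$, which gives the first claim. If $L^-=\OO u$, choose $y\in L$ with $\langle y,u\rangle=1$. The involution sends $y$ to $y-2u/\langle u,u\rangle$, so $\langle u,u\rangle$ divides $2$.

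For (iii), the span of $v$ and $v'$ is positive definite at both real places. By the Cauchy--Schwarz inequality, both conjugates of $\langle v,v'\rangle$ have absolute value at most $1$. If this algebraic integer is non-zero then equality holds, and $v'=\pm v$.
\end{proof}

\subsection{Level structures}

\begin{defi}
Consider triples $(a,b,c)$, where
\begin{itemize}
\item $a=(a_0,\dots,a_m)$ and $b=(b_1,\dots,b_j)$ together form an orthonormal basis of $L/\q L$,
\item $c=(c_1,\dots,c_j)$ is an orthonormal family in $L/3L$.
\end{itemize}
Let $\cF$ be the set of these triples modulo the relation $(a,b,c)\sim(-a,b,c)$.
\end{defi}

Let $G$ be the group of signed permutation matrices of size $m+1$, modulo $\pm1$. Let $A\cong(\Z/2\Z)^m$ be its diagonal subgroup, and let $E=\{\pm1\}^j$. Since $m+1$ is even, the determinant is well defined on $G$. For $\epsilon\in E$ put $\det\epsilon=\epsilon_1\cdots\epsilon_j$.

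The group $G\times E$ acts on $\cF$. The element $(g,\epsilon)$ replaces the row $a$ by $ag^{-1}$, and replaces $(b_k,c_k)$ by $(\epsilon_kb_k,\epsilon_kc_k)$. This commutes with the natural action of $\Gamma$.

\begin{lemma}\label{free}
Suppose that $\gamma\in\Gamma$ has finite order and sends a triple $(a,b,c)$ to $(\pm a,b,c)$. Then $\gamma=1$.
\end{lemma}

\begin{proof}
If the sign is $+$ this is Lemma \ref{lattice facts}(i). Suppose it is $-$. The same result shows that $\gamma$ is an involution, and reducing modulo $\q$ shows that $L^-$ has rank $m+1$. The vectors $c_k$ are fixed by $\gamma$, so by counting dimensions $L^-/3L^-$ is their orthogonal complement. Its determinant is thus $-\phi$, up to squares in $\F_9$. But by Lemma \ref{lattice facts}(ii) this determinant is a square, which is a contradiction.
\end{proof}

It follows that $\Gamma$ acts freely on $\HH^n\times\cF$. The quotient
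\[N=\Gamma\backslash(\HH^n\times\cF)\]
is a closed hyperbolic manifold, on which $G\times E$ acts by isometries.

\begin{lemma}\label{orientation and freeness}
The following hold.
\begin{itemize}
\item[(i)] $N$ has an orientation which each $(g,\epsilon)\in G\times E$ multiplies by $\det g\cdot\det\epsilon$.
\item[(ii)] If $u$ is a signed permutation matrix with $u^2=-1$, then for every $\epsilon\in E$ the element $(u,\epsilon)$ has no fixed point on $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an orthonormal basis of $L/\q L$, and let $\det(a,b)\in\{\pm1\}$ be the determinant with respect to it. This is well defined on $\cF$. Orient $\HH^n\times\{(a,b,c)\}$ by $\det(a,b)$ times a fixed orientation of $\HH^n$. An element $\gamma\in\Gamma$ multiplies both factors by $\det\gamma$, so the orientation descends to $N$. It has the property in (i).

Suppose $(u,\epsilon)$ fixes the image of $(x,\xi)$, where $\xi=(a,b,c)$. Then some $\gamma\in\Gamma$ fixes $x$ and satisfies $\gamma\xi=(u,\epsilon)\xi$. Its square has finite order and sends $(a,b,c)$ to $(-a,b,c)$. This contradicts Lemma \ref{free}.
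\end{proof}

\subsection{The hypersurfaces}
For $1\leq k\leq j$, let $\widetilde H_k$ be the set of $(x,(a,b,c))\in\HH^n\times\cF$ for which there is a unit vector $v_k$ with
\[\langle v_k,x\rangle=0,\qquad v_k\equiv b_k\pmod\q,\qquad v_k\equiv c_k\pmod 3.\]
By Lemma \ref{lattice facts}(iii), such a vector $v_k$ is unique. Hence $\widetilde H_k$ is a disjoint union of mirrors, and the vectors $v_k$ give it a $\Gamma$-invariant coorientation. Its image $H_k\subseteq N$ is a closed, embedded, cooriented, totally geodesic hypersurface. Each $(g,\epsilon)$ preserves $H_k$, and multiplies its coorientation by $\epsilon_k$.

By Lemma \ref{lattice facts}(iii) again, distinct $H_k$ meet orthogonally. So
\[D=H_1\cap\dots\cap H_j\]
is a closed $m$-manifold, invariant under $G\times E$. The group $E$ acts trivially on $D$. Indeed, at a point $(x,\xi)$ above $D$, the reflection in $v_k$ fixes $x$, changes the signs of $b_k$ and $c_k$, and fixes the other vectors in $\xi$.

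\begin{proposition}\label{fixed points}
As a manifold with an action of $A$, $D$ is equivariantly cobordant to $\RP^m$ with its linear action.
\end{proposition}

\begin{proof}
We first find the fixed points of $A$ on $D$. Let $(x,\xi)$ represent one, with $\xi=(a,b,c)$ and associated unit vectors $v_1,\dots,v_j$. For $t\in A$ there is a unique $\gamma_t\in\Gamma$ which fixes $x$ and satisfies $\gamma_t\xi=t\xi$. The map $t\mapsto\gamma_t$ is an injective homomorphism. By the uniqueness of $v_k$, each $\gamma_t$ fixes $v_k$.

Thus $A$ acts faithfully on the orthogonal complement of $x,v_1,\dots,v_j$, a Euclidean space of dimension $m$. Since $A$ is elementary abelian of order $2^m$, it acts as the full group of sign changes of an orthogonal basis. So $m$ of the $\gamma_t$ are reflections, in mutually orthogonal vectors of $L$. By Lemma \ref{lattice facts}(ii) we may take these vectors to have norm $1$ or $2$.

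Modulo $\q$, each of these reflections fixes $b$ and is diagonal in the basis $a$. The corresponding vector is therefore congruent to a multiple of some $a_s$. As $2$ is not a square modulo $\q$, it is a unit vector, congruent to $\pm a_s$; call it $u_s$. By orthogonality the $m$ indices $s$ are distinct. Exactly one index $i\in\{0,\dots,m\}$ is omitted, and we call it the \emph{type} of the fixed point.

The unit vectors $u_s$ and $v_k$ span an orthogonal summand of $L$. Comparing determinants, its complement has a unique generator $w$ which has norm $-\phi$ and is a positive multiple of $x$. We have $w\equiv\pm5a_i\pmod\q$. Replacing $a$ by $-a$ if necessary, and then changing the signs of the $u_s$, we may assume that
\[w\equiv5a_i\pmod\q\qquad\text{and}\qquad u_s\equiv a_s\pmod\q\quad(s\neq i).\]
Now $(x,\xi)$ is determined by $i$ and the ordered basis $(w,(u_s)_{s\neq i},(v_k)_k)$ of $L$. This basis is the image of the standard basis under an element of $\Gamma$. Hence there is at most one fixed point of type $i$. Conversely, applying the same congruences to the standard basis defines a fixed point of type $i$.

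At this point, the class of $\mathrm{diag}(t_0,\dots,t_m)$ acts through the element of $\Gamma$ which fixes $w$ and multiplies $u_s$ by $t_st_i$. So the tangent representation is the same as that of $\RP^m$ at its $i$-th coordinate point.

We may therefore join $D$ to $\RP^m$ by equivariant connected sums at all $m+1$ pairs of corresponding fixed points. The result is equivariantly cobordant to $D\sqcup\RP^m$, and has no point fixed by $A$. By a theorem of Stong \cite{St70}, an action of $(\Z/2\Z)^m$ on a closed manifold with no such point bounds equivariantly.
\end{proof}

From now on we discard the components of $N$ which do not meet $D$. What is left is still invariant under $G\times E$, and each of its components meets $H_1$.

\section{The twisting formula}\label{sec:twist}

In this section we prove \eqref{intro formula}. We keep the notation of Section \ref{sec:arith}.

\begin{defi}
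A manifold is \emph{admissible} if it has the form $\Delta\backslash\HH^n$, for a torsion-free, orientation-preserving subgroup $\Delta$ of finite index in $\Gamma$, and the image in it of some mirror is an embedded hypersurface. Let $\cH_n\subseteq\NN_n$ be the subgroup generated by the admissible manifolds.
\end{defi}

Note that $\Gamma$, and hence $\cH_n$, depends only on $n$. The condition on mirrors is needed only in Section \ref{sec:conn}.

Let $W_j=\Z^j\rtimes E$, acting on $\R^j$ by translations and sign changes. We write $\bar p\in E$ for the linear part of $p\in W_j$.

\begin{defi}
A \emph{twisting datum} is a subgroup $\Pi$ of finite index in $W_j$, together with a homomorphism $\rho:\Pi\to G$, such that:
\begin{itemize}
\item[(a)] $\det\rho(p)=\det\bar p$ for all $p\in\Pi$,
\item[(b)] if $p\neq1$ has a fixed point on $\R^j$, then $\rho(p)$ is the class of a matrix with square $-1$.
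\end{itemize}
\end{defi}

Given such a datum, we let $p\in\Pi$ act on $N$ as $(\rho(p),\bar p)$. By Lemma \ref{orientation and freeness}, this preserves the orientation of $N$, and the diagonal action on $N\times\R^j$ is free. Thus
\[M(\Pi,\rho)=\Pi\backslash(D\times\R^j)\]
is a closed $n$-manifold. The action on $D$ here is simply through $\rho$.

\begin{theorem}\label{twisting formula}
Let $(\Pi,\rho)$ be a twisting datum. There are closed manifolds $M_S$, indexed by the subsets $S\subseteq\{1,\dots,j\}$, all of whose components are admissible, such that
\[\sum_S[M_S]=[M(\Pi,\rho)].\]
In particular $[M(\Pi,\rho)]\in\cH_n$.
\end{theorem}

\begin{proof}
Choose $\delta>0$ so that each $H_k$ has a tubular neighbourhood of radius $2\delta$. Choose a smooth non-decreasing function $\eta:\R\to[0,1]$ with $\eta(-d)=1-\eta(d)$, with $\eta'(0)>0$, and with $\eta(d)=1$ for $d\geq\delta$. Applying $\eta$ to the signed distance from $H_k$, and extending by zero, gives a smooth map $h_k:N\to\R/\Z$. It has $1/2$ as a regular value, with preimage $H_k$, and it satisfies
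\[h_k((g,\epsilon)y)=\epsilon_kh_k(y).\]

Let $Y=\Pi\backslash(N\times\R^j)$, a closed manifold of dimension $n+j$. Write points of $N\times\R^j$ as $(y,z)$. Define $M_S\subseteq Y$ by the $\Pi$-invariant conditions
\[z_k\equiv h_k(y)\pmod\Z\quad\text{for }k\in S,\qquad z_k\equiv0\pmod\Z\quad\text{for }k\notin S.\]
The solution set in $N\times\R^j$ is a covering space of $N$. It inherits a hyperbolic metric and an orientation, and $\Pi$ preserves both. So $M_S$ is a closed oriented hyperbolic manifold. The group $G\times E$ acts only on level structures, so the coordinate $x\in\HH^n$ gives charts on $M_S$ with transition maps in $\Gamma$. Each component is therefore a quotient of $\HH^n$ by a subgroup of $\Gamma$. The condition $y\in H_1$ defines an embedded hypersurface meeting every component. Hence the components are admissible.

Next, consider the three expressions
\[\sin\pi(z_k-h_k(y)),\qquad \sin\pi z_k,\qquad \cos\pi h_k(y).\]
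They are defined on $Y$ up to sign. The substitutions $z_k\mapsto z_k+1$, $h_k\mapsto h_k+1$ and $(z_k,h_k)\mapsto(-z_k,-h_k)$ multiply them by
\[(-1,-1,1),\qquad(-1,1,-1),\qquad(-1,-1,1)\]
respectively. So they are sections of three line bundles on $Y$. In each case the product of the three signs is $1$, so the tensor product of these bundles is trivial. If $\alpha_k,\beta_k,\gamma_k\in H^1(Y,\F_2)$ are their first Stiefel--Whitney classes, then
\begin{equation}\label{three classes}
\alpha_k+\beta_k=\gamma_k.
\end{equation}
The submanifold $M_S$ is cut out transversally by sections of the first two kinds, and $M(\Pi,\rho)$ by those of the third kind. Their Poincar\'e duals are thus $\prod_{k\in S}\alpha_k\prod_{k\notin S}\beta_k$ and $\prod_k\gamma_k$. Multiply the relations \eqref{three classes} together and expand. This shows that the fundamental classes of the $M_S$ sum to that of $M(\Pi,\rho)$ in $H_n(Y,\F_2)$.

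Finally, let $\tau=\Pi\backslash(TN\times\R^j)$, a bundle of rank $n$ on $Y$. By construction it restricts to the tangent bundle of each $M_S$. The coorientations of the $H_k$ identify $TN|_D$ with $TD\oplus\R^j$, where $p\in\Pi$ acts on the second summand by $\bar p$. So $\tau$ also restricts to the tangent bundle of $M(\Pi,\rho)$. Evaluating monomials in the $w_i(\tau)$ on the fundamental classes, we find that $\bigsqcup_SM_S$ and $M(\Pi,\rho)$ have the same Stiefel--Whitney numbers. By \cite{Thom} they are cobordant.
\end{proof}

\section{Projective bundles over flat bases}\label{sec:flat}

In this section we apply Theorem \ref{twisting formula} to two kinds of twisting data.

\subsection{Flat manifolds}
Call a manifold \emph{cubical} if it is $\Pi\backslash\R^j$ for some $j\geq0$ and some torsion-free subgroup $\Pi$ of finite index in $W_j$. Products of cubical manifolds are cubical.

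If $\ell$ is a line bundle on a cubical manifold, with holonomy $\chi:\Pi\to\{\pm1\}$, then $\PP(\R\oplus\ell)$ is cubical too. Indeed, it is the circle bundle on which $\chi$ acts by a reflection. It is therefore the quotient of $\R^j\times\R$ by the maps $(z,z')\mapsto(pz,\chi(p)z'+k)$, for $p\in\Pi$ and $k\in\Z$.

Put $B=\RP^\infty$. We regard $\NN_*(B^r)$ as the bordism group of closed manifolds equipped with $r$ line bundles.

\begin{lemma}\label{cubical span}
Every element in the kernel of $\NN_*(B^r)\to\NN_*$ is represented by a disjoint union of cubical manifolds.
\end{lemma}

\begin{proof}
Let $y$ be the Euler class of $\lambda\to B$ in unoriented cobordism. The $\NN_*$-module $\NN_*(B)$ is free on the classes $\mu_0,\mu_1,\dots$ dual to the powers of $y$, where $\mu_0$ is the class of a point. The kernel in question is spanned by the classes $Z\mu_{i_1}\times\dots\times\mu_{i_r}$, with $Z\in\NN_*$ and some $i_k>0$. Let $C\subseteq\NN_*(B)$ be the subgroup generated by cubical manifolds with a line bundle. It suffices to prove that $Z\mu_i\in C$ for all $Z$ and all $i\geq1$.

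The subgroup $C$ is closed under the product on $\NN_*(B)$ induced by tensor product of line bundles. It is also closed under the operation sending $(X,\ell)$ to $(\PP(\R\oplus\ell),\lambda)$. We claim that this operation sends $\sum Z_i\mu_i$ to $\sum Z_i\mu_{i+1}$. The zero locus of the projection $\lambda\to\R$ is $\PP(\ell)=X$, on which $\lambda$ restricts to $\ell$. Thus cap product with $y$ undoes the operation. Moreover $\PP(\R\oplus\ell)$ is a linear circle bundle, so it bounds, and the coefficient of $\mu_0$ in its class is zero. This proves the claim.

We now argue by induction on $d=\dim Z$. The case $d=0$ follows by applying the operation repeatedly to $\mu_0$. Let $d>0$, and let
\[F(s,t)=s+t+\sum_{i,k\geq1}a_{ik}s^it^k,\qquad a_{ik}\in\NN_{i+k-1},\]
be the formal group law of unoriented cobordism. The $a_{ik}$ generate the ring $\NN_*$ \cite{Qui}, so we may assume that $Z=Z'a_{ik}$. The coefficient of $\mu_l$ in $\mu_i\mu_k$ is the coefficient of $s^it^k$ in $F(s,t)^l$. Hence
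\[(Z'\mu_i)\cdot\mu_k=Z\mu_1+\sum_{l\geq2}Z_l\mu_l,\qquad Z_l\in\NN_{d+1-l}.\]
By induction, the left hand side and all the $Z_l\mu_l$ lie in $C$. So $Z\mu_1\in C$, and the operation above gives $Z\mu_l\in C$ for every $l\geq1$.
\end{proof}

\begin{proposition}\label{theta}
Let $n\geq2$, and let $0\leq j<n$ with $m=n-j$ odd. There is a homomorphism
\[\theta:\NN_j\longrightarrow\NN_n/\cH_n\]
with the following property. If $V$ is a split bundle of rank $m+1$ on a closed $j$-manifold $X$, and $\PP(V)$ is orientable, then $[\PP(V)]\equiv\theta(X)\pmod{\cH_n}$.
\end{proposition}

\begin{proof}
Define a homomorphism $\Phi:\NN_j(B^m)\to\NN_n$ by
\[\Phi(X,\ell_1,\dots,\ell_m)=[\PP(\ell_0\oplus\dots\oplus\ell_m)],\qquad\ell_0=\det TX\otimes\ell_1\otimes\dots\otimes\ell_m.\]
The projective bundles occurring here are exactly those in the statement. We must show that $\Phi$ maps the kernel of $\NN_j(B^m)\to\NN_j$ into $\cH_n$. For $j=0$ this kernel is zero. By Lemma \ref{cubical span} we may thus assume that $j\geq1$ and that $X=\Pi\backslash\R^j$ is cubical.

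The holonomies of $\ell_0,\dots,\ell_m$ give a homomorphism $\rho:\Pi\to A$. Condition (a) holds by the choice of $\ell_0$, and condition (b) is vacuous. The projective bundle is $\Pi\backslash(\RP^m\times\R^j)$. Applying the same construction to the equivariant cobordism of Proposition \ref{fixed points} shows that it is cobordant to $M(\Pi,\rho)$. Now use Theorem \ref{twisting formula}.
\end{proof}

\subsection{The projective plane}

\begin{proposition}\label{projective plane}
If $n\geq3$ is odd then $\theta(\RP^2)=0$.
\end{proposition}

\begin{proof}
Take $j=2$ and $m=n-2$. Let $\Pi\leq W_2$ be generated by the glide reflections
\[(z_1,z_2)\mapsto(z_1+1,1-z_2)\qquad\text{and}\qquad(z_1,z_2)\mapsto(1-z_1,z_2+1).\]
This is the wallpaper group $pgg$. The orbifold $\Pi\backslash\R^2$ is a projective plane with two cone points of order $2$. It is the union of a M\"obius band and a disc containing the cone points, and correspondingly
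\[\Pi=\langle q,p_1,p_2\mid p_1^2=p_2^2=q^2p_1p_2=1\rangle.\]
The non-trivial elements having a fixed point are the conjugates of $p_1$ and $p_2$.

Let $r=\mathrm{diag}(-1,1,\dots,1)$. Let $u$ be the block diagonal matrix made of $(m+1)/2$ rotations through a right angle, so that $u^2=-1$ and $\det u=1$. Both $r$ and $u$ have order $2$ in $G$. Hence $\rho(q)=r$ and $\rho(p_1)=\rho(p_2)=u$ define a twisting datum, and $[M(\Pi,\rho)]\in\cH_n$.

The monodromy around the boundary of the M\"obius band is trivial. So $M(\Pi,\rho)$ is a union of two pieces with common boundary $S^1\times D$. It is cobordant to the disjoint union of the two closed manifolds obtained by capping off these pieces with the product of a disc and $D$. They are
\[(S^2\times D)/\langle(-1,r)\rangle\qquad\text{and}\qquad(S^2\times D)/\langle(\iota,u)\rangle,\]
where $\iota$ is a half-turn of $S^2$. The second bounds, because $u$ acts freely on $D$ and $\iota$ extends over the ball. By Proposition \ref{fixed points}, the first is cobordant to the bundle $\PP(\lambda\oplus\R^m)$ over $\RP^2$. This is orientable, so it represents $\theta(\RP^2)$.
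\end{proof}

\section{Orientable projective bundles and torsion classes}\label{sec:proj}

In this section we show that $\cH_n=T_n$. We fix $n\geq2$ throughout.

\subsection{The vanishing of $\theta$}
The following relation lets us trade dimensions between the base and the fibre.

\begin{lemma}\label{three term}
Let $V_1,V_2,V_3$ be split bundles of odd ranks $r_1,r_2,r_3$ on a closed manifold $Z$. Suppose that $w_1(V_1\oplus V_2\oplus V_3)=w_1(Z)$ and that $\dim Z+r_1+r_2+r_3=n+2$. Then
\[\theta(\PP(V_1))+\theta(\PP(V_2))+\theta(\PP(V_3))=0.\]
\end{lemma}

\begin{proof}
The sphere bundle $S(V_1\oplus V_2\oplus V_3)$ is an orientable $(n+1)$-manifold. Let $K$ be the group of order $4$ which changes the signs of an even number of the summands. Since the ranks are odd, $K$ preserves the orientation. It acts freely away from the three disjoint submanifolds $S(V_i)$.

Remove open invariant tubular neighbourhoods of these submanifolds, and divide by $K$. We obtain a compact orientable manifold whose boundary is in three parts. The first is
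\[\big(S(V_1)\times_ZS(V_2\oplus V_3)\big)/K.\]
This is the projective bundle of $(\lambda\otimes V_2)\oplus V_3$ over $\PP(V_1)$. It is orientable, and the vector bundle is split of even rank, so it represents $\theta(\PP(V_1))$. The other two parts are treated in the same way.
\end{proof}

Let $I\subseteq\NN_*$ be the subgroup generated by the classes $[\PP(V)]-[Z\times\RP^2]$, for split bundles $V\to Z$ of rank $3$. It is a homogeneous ideal. The generators of $\NN_*$ used in the next proof are taken from Stong \cite{St73}.

\begin{lemma}\label{even euler}
A closed $d$-manifold with even Euler characteristic has class in $I$.
\end{lemma}

\begin{proof}
By \cite{Thom}, $\NN_*$ is a polynomial ring over $\F_2$ with one generator in each degree $e$ not of the form $2^i-1$. A manifold serves as a generator if its characteristic number $s_e$, defined by the $e$-th power sum, is non-zero.

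For $k+l=e-2$, let $R$ be the projective bundle of $\lambda_1\oplus\lambda_2\oplus\R$ over $\RP^k\times\RP^l$, where $\lambda_1$ and $\lambda_2$ are the tautological bundles of the factors. With $y_i=w_1(\lambda_i)$ and $x=w_1(\lambda)$ we have
\[s_e(R)=\big\langle x^e+(x+y_1)^e+(x+y_2)^e,[R]\big\rangle=1+\binom{e-1}{k}+\binom{e-1}{l}=1+\binom{e}{k+1}.\]
If $e+1$ is not a power of $2$, then $\binom{e}{k+1}$ is even for some $0\leq k\leq e-2$. So each generator may be taken to be of the form $[R]$, which modulo $I$ is a multiple of $[\RP^2]$.

By induction on the degree, $\NN_*/I$ is spanned by the powers of $[\RP^2]$. These have odd Euler characteristic, whereas the elements of $I$ have even Euler characteristic. The lemma follows.
\end{proof}

\begin{proposition}\label{theta vanishes}
The homomorphisms $\theta$ of Proposition \ref{theta} are all zero.
\end{proposition}

\begin{proof}
Fix $j<n$ with $n-j$ odd. Let $V$ be a split bundle of rank $3$ on a closed $(j-2)$-manifold $Z$. Apply Lemma \ref{three term} with $V_1=V$, $V_2=\det V\otimes\det TZ$ and $V_3=\R^{n-j}$. This gives
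\[\theta(\PP(V))=\theta(Z)+\theta(Z\times\RP^{n-j-1}).\]
The right hand side does not depend on $V$, so $\theta$ vanishes on $I\cap\NN_j$. By Lemma \ref{even euler}, it remains to treat the case where $j=2k$ is even, and to show that $t_k:=\theta(\RP^{2k})$ is zero.

In this case $n=2h+1$ is odd, and $0\leq k\leq h$. Taking $Z$ to be a point in Lemma \ref{three term}, we get
\[t_{k_1}+t_{k_2}+t_{k_3}=0\qquad\text{whenever }k_1+k_2+k_3=h.\]
For $k<h$, comparing the triples $(k+1,0,h-k-1)$ and $(k,1,h-k-1)$ gives $t_{k+1}=t_k+t_1+t_0$. We have $t_0=0$ because $\RP^n$ bounds, and $t_1=0$ by Proposition \ref{projective plane}. So every $t_k$ vanishes.
\end{proof}

\subsection{Generators for the torsion subgroup}
The next lemma is well known (see \cite{Ros}). We recall how it follows from the work of Wall.

\begin{lemma}\label{reversing}
Every class in $T_n$ contains a manifold with an orientation-reversing involution.
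\end{lemma}

\begin{proof}
Let $\mathcal W_*\subseteq\NN_*$ consist of the classes of manifolds whose first Stiefel--Whitney class is induced by a map to $S^1$. Let $\partial:\mathcal W_{n+1}\to\Omega_n$ be given by taking a regular fibre of such a map. Wall \cite{Wall} proves that the image of $\partial$ is $T_n$. He also shows that the ring $\mathcal W_*$ is generated by orientable manifolds, together with mapping tori of orientation-reversing involutions of orientable manifolds.

Since $\partial$ kills orientable manifolds, it is enough to consider $\partial(Q\times Z)$. Here $q:Q\to S^1$ is the mapping torus of such an involution $\sigma$, and $w_1(Z)$ is induced by $f:Z\to S^1$. The map $q-f$ induces $w_1(Q\times Z)$, and its fibre over $0$ is the bundle $f^*Q$ over $Z$. The involution $\sigma$ acts fibrewise on this bundle, and reverses its orientation.
\end{proof}

\begin{proposition}\label{generation}
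We have $\cH_n=T_n$.
\end{proposition}

\begin{proof}
The inclusion $\cH_n\subseteq T_n$ follows from the vanishing of Pontryagin numbers, as in the introduction.

Conversely, let $X$ be a closed oriented $n$-manifold with an orientation-reversing involution. By Conner and Floyd \cite[Section 24]{CF} we have
\[[X]=\sum_Z[\PP(\nu_Z\oplus\R)],\]
where $Z$ runs over the components of the fixed set and $\nu_Z$ is the normal bundle. Each $\nu_Z$ has odd rank $m$, and $w_1(\nu_Z)=w_1(Z)$. So $U=\nu_Z\otimes\det TZ$ is orientable, and the corresponding term of the sum is $[\PP(U\oplus\det TZ)]$.

This term depends only on the class of $(Z,U)$ in $\NN_{n-m}(BSO(m))$. The diagonal subgroup of $SO(m)$ induces a map $B^{m-1}\to BSO(m)$ which is injective on cohomology with $\F_2$-coefficients. It is therefore surjective on unoriented bordism \cite[Section 17]{CF}. So we may assume that $U$ is split. Then $U\oplus\det TZ$ is split of even rank, and its projective bundle is orientable. By Propositions \ref{theta} and \ref{theta vanishes}, its class lies in $\cH_n$. Thus $[X]\in\cH_n$, and Lemma \ref{reversing} finishes the proof.
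\end{proof}

\section{Connected representatives}\label{sec:conn}

In this section we join the components of a representative without changing its class.

We will use the following standard observation. Suppose that closed manifolds $X$ and $X'$ each contain a two-sided copy of a closed connected hypersurface $H$. Cut both along $H$, and glue the two resulting copies of $H$ in $X$ to those in $X'$. We call this \emph{crosswise gluing}. The result is cobordant to $X\sqcup X'$, and is orientable if $X$ and $X'$ are. A cobordism is obtained by attaching $H\times[-1,1]\times[0,1]$ to $(X\sqcup X')\times[0,1]$ along the two tubular neighbourhoods.

\begin{proposition}\label{connected}
Every class in $\cH_n$ contains an orientable manifold $\Delta\backslash\HH^n$, where $\Delta$ is a torsion-free subgroup of finite index in $\Gamma$.
\end{proposition}

\begin{proof}
Represent the class by a non-empty disjoint union of admissible manifolds $M_i=\Delta_i\backslash\HH^n$; for the zero class, take two copies of any one. The stabiliser in $\Gamma$ of a mirror is the centraliser of its reflection, so it acts cocompactly on the mirror. Fix a mirror $P_0$, and let $\Lambda_0$ be the subgroup of $\bigcap_i\Delta_i$ preserving each side of $P_0$. Put $H_0=\Lambda_0\backslash P_0$.

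It suffices to replace each $M_i$ by a cobordant connected orientable manifold, again covering $\Gamma\backslash\HH^n$, which contains a two-sided non-separating copy of $H_0$. Successive crosswise gluings along $H_0$ then give a connected manifold. It has charts in $\HH^n$ with transition maps in $\Gamma$, so it has the required form.

Write $M=\Delta\backslash\HH^n$ for one of the $M_i$. Let $P$ be a mirror whose image in $M$ is embedded, let $\Lambda\leq\Delta$ be the subgroup preserving each side of $P$, and put $H=\Lambda\backslash P$. Cutting $M$ along the image of $P$ exposes two boundary components isometric to $H$, or just one if that image is one-sided.

Choose a small half-space $U$, disjoint from $P$, whose $\Lambda$-translates have disjoint closures in the closed ball. Choose $U_0$ similarly for $P_0$ and $\Lambda_0$. Let $U_1,U_2\subseteq U$ be half-spaces with disjoint closures. The pairs of fixed points of hyperbolic elements of $\Delta$ are dense in $\partial\HH^n\times\partial\HH^n$. So for $i=1,2$ some $g_i\in\Delta$ maps the closure of $\HH^n\setminus U_0$ into the interior of $U_i$.

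By the Klein--Maskit combination theorem \cite{Mas}, the groups $\Lambda$, $g_1\Lambda_0g_1^{-1}$ and $g_2\Lambda_0g_2^{-1}$ generate their free product $\Theta\leq\Delta$, which is geometrically finite. The manifold $\Theta\backslash\HH^n$ is obtained from the three individual quotients by removing half-spaces and gluing along $\partial U_1$ and $\partial U_2$. It therefore contains disjoint two-sided copies of $H$, $H_0$ and $H_0$, which can be joined by arcs in a single component of their complement.

Geometrically finite subgroups of $\Delta$ are separable, by Bergeron, Haglund and Wise \cite{BHW}. By Scott's criterion \cite{Sco}, a neighbourhood of the three hypersurfaces and the arcs embeds in a finite cover of $M$. Cut this cover along the three hypersurfaces, and let $W$ be the component containing the arcs. Its boundary includes a copy of $H$ and two copies of $H_0$.

Double $W$ along all of its boundary except this copy of $H$. The result $W'$ is connected, has two boundary components isometric to $H$, and contains a non-separating copy of $H_0$. Now cut $M$ along the image of $P$, attach $W'$ to an exposed copy of $H$, and reglue as before using the other boundary component of $W'$. This gives a connected hyperbolic manifold containing a non-separating copy of $H_0$. Its transition maps lie in $\Gamma$, since reflections in mirrors do. As a smooth manifold, it is a crosswise gluing of $M$ with the closed double of $W$. That double is orientable and bounds, so the new manifold is orientable and cobordant to $M$.
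\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
We saw in the introduction that the class of a closed oriented hyperbolic manifold has finite order. Conversely, let $x\in T_n$. By Propositions \ref{generation} and \ref{connected}, there is a closed connected oriented hyperbolic manifold with the same image as $x$ in $\NN_n$. Its oriented class lies in $T_n$, and $T_n$ injects into $\NN_n$. So its oriented class is $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dimensions}]
By Wall's computation \cite{Wall}, the dimensions listed are exactly those in which $T_n\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{twice a square}]
Let $M$ be a closed oriented manifold of dimension $4k+1$. The linking pairing on the torsion subgroup of $H_{2k}(M,\Z)$ is non-degenerate and antisymmetric. So the order of this group is a square or twice a square, according as it has an even or an odd number of cyclic summands of even order. By Lusztig, Milnor and Peterson \cite{LMP}, this parity is the Stiefel--Whitney number $w_2w_{4k-1}[M]$.

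Now let $X=SU(3)/SO(3)\times\mathbb{CP}^{2k-2}$. The torsion subgroup of $H_{2k}(X,\Z)$ is $\Z/2\Z$. Since $4k+1$ is odd, the class of $X$ has finite order. By Theorem \ref{main} it contains a closed connected hyperbolic manifold, and this manifold has the required property.
\end{proof}

\end{document}
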